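\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hd}{\mathcal{H}^{d-1}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dH}{\,\mathrm{d}\mathcal{H}^{d-1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sm}{\setminus}
\newcommand{\iso}{{1-1/d}}

\begin{document}

\title[Integral representation and a piecewise Korn inequality]{Integral representation with decoupled cell formulas in linear elasticity, and a piecewise Korn inequality in every dimension}
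\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an integral representation theorem for energies of linear elasticity with surface discontinuities, for all $d\ge2$ and $1<p<\infty$. The energy is bounded from below by Griffith's functional, while from above any concave growth in the crack opening is allowed. The bulk density is given by a cell problem on Sobolev functions. Under a continuity condition on the traces, which cannot be dropped, the surface density is given by a cell problem on piecewise rigid functions. If the upper and lower growth match, the same holds for $\Gamma$-limits, so that bulk and surface terms do not interact. If they do not match, a $\Gamma$-limit in $GSBD^p$ need not be an integral functional, in contrast with $GSBV^p$. The main tool is a piecewise Korn inequality in $GSBD^p$, valid in every dimension and with the optimal exponent.
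\end{abstract}

\maketitle

\section{Introduction}

Relaxed energies and $\Gamma$-limits are defined abstractly, and an integral representation theorem is needed to identify them. For free-discontinuity problems the usual route is the \emph{global method for relaxation} of {\sc Bouchitt\'e, Fonseca, Leoni, and Mascarenhas} \cite{BFLM,BFM}, which expresses the densities through Dirichlet problems on small balls. When the full gradient is controlled, the theory is rather complete. {\sc Cagnetti, Dal Maso, Scardia, and Zeppieri} \cite{CDSZ}, extending \cite{BDV}, treat surface densities lying between a constant and a linear function of the jump. They show that $\Gamma$-limits are integral functionals on $GSBV^p$, and that bulk and surface terms pass to the limit separately.

In linear elasticity only the symmetric part $e(u)$ of the gradient is controlled. The model energies are
\begin{equation}\label{eq:G}
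\G_\psi(u,B)=\int_B|e(u)|^p\dx+\int_{J_u\cap B}\psi(|[u]|)\dH ,
\end{equation}
defined on the space $GSBD^p$ of {\sc Dal Maso} \cite{DM}. The choice $\psi\equiv1$ gives Griffith's energy $\G_1$. {\sc Conti, Focardi, and Iurlano} \cite{CFI} represented functionals comparable to $\G_\psi$ for $\psi(t)=1+t$ and $d=2$. {\sc Crismale, Friedrich, and Solombrino} \cite{CFS} did so in every dimension, for $\psi\equiv1$ and for $\psi(t)=1+t$. Their cell problems range over the whole energy space, and they observe that the more general upper bound of \cite{CDSZ} would call for a truncation method. {\sc Friedrich, Perugini, and Solombrino} \cite{FPS} then proved $\Gamma$-compactness for $\psi\equiv1$ and reduced the bulk cell problem to Sobolev functions. They reduced the surface cell problem to piecewise rigid functions for densities independent of the traces, provided that $d=2$ and $p\ge2$, or that the surface density is continuous and does not vary along the sequence. Energies defined only on piecewise rigid functions are studied in \cite{FS2,DF}.

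The restriction to the plane comes from the \emph{piecewise Korn inequality} of {\sc Friedrich} \cite{Fr} and its refinement in \cite{FS1}. It replaces the coarea formula, but it was available only for $d=2$, and it controls the gradient only in $L^q$ with $q<p$. Both limitations are pointed out in \cite{Fr}. In higher dimensions one has the Korn inequality of {\sc Cagnetti, Chambolle, and Scardia} \cite{CCS}, which gives information only if the jump set is small.

In this paper we remove these restrictions. We obtain the following results for all $d\ge2$, all $1<p<\infty$, and every concave nondecreasing $\psi$ with $\psi(0)=1$.
\begin{itemize}
\item Theorem \ref{th:main} represents lower semicontinuous functionals lying between $\G_1$ and $\G_\psi$, with decoupled cell formulas. It contains both representation theorems of \cite{CFS} for linear elasticity.
\item Theorem \ref{th:gamma} does the same for $\Gamma$-limits of functionals comparable to $\G_\psi$. The surface densities may depend on the traces.
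\item Theorem \ref{th:korn} is the piecewise Korn inequality in dimension $d$, with $q=p$ and with an arbitrarily small additional jump set.
\item Proposition \ref{prop:ex} shows that the verbatim analogue of \cite{CDSZ} in $GSBD^p$ is false.
\end{itemize}
The case $p=1$ and densities vanishing at zero opening are not covered.

We describe the proof of Theorem \ref{th:korn}, on which the rest depends. Instead of the John domains used in \cite{Fr}, we work with sets that satisfy a relative isoperimetric inequality and an upper density bound for the perimeter. First we show that Korn's inequality holds on such sets with a uniform constant. For this, a compactness argument based on piecewise rigidity \cite{CGP} gives an estimate on every ball, and a level set argument in the style of {\sc Caffarelli and Peral} \cite{CP} turns it into an $L^p$ bound. Then we show that every bounded set of finite perimeter can be cut into such sets, up to a small volume and at a small cost in perimeter. This uses a stopping time and a minimal partition with a concave volume term, in the spirit of expander decompositions of graphs. Related devices appear in \cite[Section 8]{NY} and in \cite{ACMM}, respectively. The representation itself follows the scheme of \cite{BFLM,BFM,CFS}. The new point there is a cut-off which is smooth where the displacement is small and sharp where it is large.

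Section \ref{sec:main} contains the statements and Section \ref{sec:prel} the preliminaries. In Section \ref{sec:korn} we prove the piecewise Korn inequality and derive a fundamental estimate. The global method is carried out in Section \ref{sec:global}, up to three lemmas whose proofs occupy Sections \ref{sec:bulk} and \ref{sec:surf}. Section \ref{sec:ex} contains the counterexamples.

\section{The integral representation result}\label{sec:main}

Throughout, $d\ge2$, $1<p<\infty$, and $\Omega\subset\R^d$ is a bounded open set with Lipschitz boundary. We write $\mathcal A(\Omega)$ and $\mathcal B(\Omega)$ for its open and Borel subsets, $|E|$ for the Lebesgue measure of $E$, and $\gamma_k$ for the volume of the unit ball of $\R^k$. We also set $\Per(E;B)=\hd(\partial^*E\cap B)$ and $\Per(E)=\Per(E;\R^d)$. A \emph{rigid motion} is an affine map with skew-symmetric gradient. The space $PR(\Omega)$ consists of the functions $\sum_ja_j\chi_{P_j}$, where the $a_j$ are rigid motions and $(P_j)$ is a Caccioppoli partition of $\Omega$.

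Fix a continuous, concave, nondecreasing $\psi\colon[0,\infty)\to[1,\infty)$ with $\psi(0)=1$, and set
\[
X_\psi(\Omega)=\{u\in GSBD^p(\Omega)\colon \G_\psi(u,\Omega)<\infty\}.
\]
This is $GSBD^p(\Omega)$ for $\psi\equiv1$, and $SBD^p(\Omega)$ for $\psi(t)=1+t$ by \cite[Proposition 3.2]{CFS}. For $\F\colon X_\psi(\Omega)\times\mathcal B(\Omega)\to[0,\infty)$ and constants $0<\alpha\le\beta$ we consider the following conditions, required for all $u,v\in X_\psi(\Omega)$, $A\in\mathcal A(\Omega)$, and $B\in\mathcal B(\Omega)$:
\begin{itemize}
\item[(H$_1$)] $\F(u,\cdot)$ is a Borel measure;
\item[(H$_2$)] $\F(\cdot,A)$ is lower semicontinuous for convergence in measure on $\Omega$;
\item[(H$_3$)] $\F(u,A)=\F(v,A)$ whenever $u=v$ a.e.\ in $A$;
\item[(H$_4$)] $\alpha\,\G_1(u,B)\le\F(u,B)\le\beta\,(|B|+\G_\psi(u,B))$.
\end{itemize}
We write (H$_4^\psi$) for (H$_4$) with $\G_\psi$ in place of $\G_1$ on the left. For the surface cell formula we also use continuity in the traces:
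\begin{itemize}
\item[(H$_5$)] there is a nondecreasing $\sigma\colon[0,1]\to[0,\infty)$ with $\sigma(0+)=0$ such that $\F(v,S)\le(1+\sigma(t))\F(u,S)$ whenever $\|u-v\|_{L^\infty}\le t\le1$ and $S\subset J_u\cap J_v$ is a Borel set.
\end{itemize}
Let
\[
\m_\F(u,A)=\inf\{\F(v,A)\colon v\in X_\psi(\Omega),\ v=u\text{ near }\partial A\}.
\]
We write $\m^{1,p}_\F$ and $\m_\F^{PR}$ for the same infimum restricted to $v\in W^{1,p}(\Omega;\R^d)$ and to $v\in PR(\Omega)$, respectively. Let $\ell_{x_0,u_0,\xi}(x)=u_0+\xi(x-x_0)$, and let $u_{x_0,a,b,\nu}$ equal $a$ on $\{(x-x_0)\cdot\nu>0\}$ and $b$ elsewhere. We call $\F$ an \emph{integral functional} if, for some nonnegative $f$ and $g$,
\begin{equation}\label{eq:rep}
\F(u,B)=\int_Bf(x,u,\nabla u)\dx+\int_{J_u\cap B}g(x,u^+,u^-,\nu_u)\dH .
\end{equation}

\begin{theorem}[Integral representation]\label{th:main}
Let $\F$ satisfy {\rm(H$_1$)--(H$_4$)}. Then \eqref{eq:rep} holds for all $u\in X_\psi(\Omega)$ and $B\in\mathcal B(\Omega)$, with
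\[
f(x_0,u_0,\xi)=\limsup_{\eps\to0}\frac{\m_\F(\ell_{x_0,u_0,\xi},B_\eps(x_0))}{\gamma_d\eps^d},\qquad
g(x_0,a,b,\nu)=\limsup_{\eps\to0}\frac{\m_\F(u_{x_0,a,b,\nu},B_\eps(x_0))}{\gamma_{d-1}\eps^{d-1}} .
\]
The function $f$ is unchanged if $\m_\F$ is replaced by $\m_\F^{1,p}$. If {\rm(H$_5$)} holds, the function $g$ is unchanged if $\m_\F$ is replaced by $\m_\F^{PR}$.
\end{theorem}

\begin{theorem}[$\Gamma$-limits]\label{th:gamma}
Let $(\F_n)$ satisfy {\rm(H$_1$)}, {\rm(H$_3$)}, and {\rm(H$_4^\psi$)} with the same $\alpha,\beta$. There is a subsequence along which $\F_n(\cdot,A)$ $\Gamma$-converges in $X_\psi(\Omega)$, for convergence in measure, for every $A\in\mathcal A(\Omega)$. Along any such subsequence the limit has the form \eqref{eq:rep} on $X_\psi(\Omega)\times\mathcal A(\Omega)$, with
\begin{equation}\label{eq:fg}
\begin{aligned}
f(x_0,u_0,\xi)&=\limsup_{\eps\to0}\limsup_{n\to\infty}\frac{\m_{\F_n}(\ell_{x_0,u_0,\xi},B_\eps(x_0))}{\gamma_d\eps^d},\\
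g(x_0,a,b,\nu)&=\limsup_{\eps\to0}\limsup_{n\to\infty}\frac{\m_{\F_n}(u_{x_0,a,b,\nu},B_\eps(x_0))}{\gamma_{d-1}\eps^{d-1}} .
\end{aligned}
\end{equation}
If the $\F_n$ are integral functionals, $f$ is unchanged if $\m_{\F_n}$ is replaced by $\m^{1,p}_{\F_n}$. If they satisfy {\rm(H$_5$)} with the same $\sigma$, then $g$ is unchanged if $\m_{\F_n}$ is replaced by $\m^{PR}_{\F_n}$.
\end{theorem}

Both results rest on the following inequality.

\begin{theorem}[Piecewise Korn inequality]\label{th:korn}
For every $\theta\in(0,1)$ there is $C=C(d,p,\theta)$, independent of $\Omega$, with the following property. Let $u\in GSBD^p(\Omega)$ and $L=\hd(J_u)+\hd(\partial\Omega)$. Then there is $r\in PR(\Omega)$ such that $v=u-r\in SBV^p(\Omega;\R^d)\cap L^\infty(\Omega;\R^d)$ and
\[
\hd(J_r\sm J_u)\le\theta L,\qquad
\|\nabla v\|_{L^p(\Omega)}\le C\|e(u)\|_{L^p(\Omega)},\qquad
\|v\|_{L^\infty(\Omega)}\le C\,\frac{|\Omega|^{1-1/p}}{L}\,\|e(u)\|_{L^p(\Omega)} .
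\]
\end{theorem}

Since $e(v)=e(u)$, the exponent of $\nabla v$ cannot be improved. The next statement shows where the theory stops.

\begin{proposition}\label{prop:ex}
{\rm(a)} There is a functional satisfying {\rm(H$_1$)--(H$_4$)} with $\psi\equiv1$ for which \eqref{eq:rep} fails if $g$ is computed with $\m_\F^{PR}$.

{\rm(b)} Let $\Omega=(-2,2)^2$. There are Borel functions $c_n\colon\Omega\to(0,1]$ and $u\in GSBD^p(\Omega)$ such that the functionals
\[
\F_n(v,A)=\int_A|e(v)|^p\dx+\int_{J_v\cap A}\big(1+c_n(x)|[v]|\big)\,\mathrm d\mathcal H^1,\qquad v\in GSBD^p(\Omega),
\]
satisfy, for convergence in measure,
\[
\Gamma\text{-}\liminf_n\F_n(u,\Omega)=+\infty,\qquad \sup_{\rho>0}\ \Gamma\text{-}\limsup_n\F_n\big(u,\Omega\sm\overline{B_\rho(0)}\big)<+\infty .
\]
In particular, no subsequence has a $\Gamma$-limit of the form \eqref{eq:rep} on $GSBD^p(\Omega)\times\mathcal A(\Omega)$.
\end{proposition}

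\begin{remark}
(i) An integral functional satisfies (H$_5$) if $g(x,a',b',\nu)\le(1+\sigma(t))\,g(x,a,b,\nu)$ whenever $|a-a'|,|b-b'|\le t\le1$. No continuity in $x$ and no monotonicity in the jump is required.

(ii) Let $\F_n$ have densities $f_n$, $g_n$ and satisfy (H$_5$) uniformly. By Theorem \ref{th:gamma}, $f$ depends only on $(f_n)$ and $g$ only on $(g_n)$, because the bulk energy of a piecewise rigid function in $B_\eps$ is $O(\eps^d)$. If replacing $\limsup_n$ by $\liminf_n$ does not change the two cell formulas, all subsequential limits coincide and the whole sequence $\Gamma$-converges.

(iii) For $\psi\equiv1$ the first assertion of Theorem \ref{th:main} is \cite[Theorem 2.1]{CFS}. For $\psi(t)=1+t$ it is \cite[Theorem 7.1]{CFS} under a weaker lower bound. For integral functionals and $\psi\equiv1$, $\Gamma$-compactness and the reduction to Sobolev competitors go back to \cite{FPS}.

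(iv) Formula \eqref{eq:rep} persists for $\alpha=0$: apply Theorem \ref{th:main} to $\F+\G_1$ and subtract.

(v) The surface densities in Proposition \ref{prop:ex}(b) satisfy all the assumptions of \cite{CDSZ}.
\end{remark}

\section{Preliminaries}\label{sec:prel}

Inclusions between jump sets and essential boundaries are understood up to $\hd$-null sets. Constants $C$ may change from line to line.

\subsection{Function spaces and known results}
We refer to \cite{AFP} for $SBV$ and for sets of finite perimeter. If $E$ is bounded and $S$ is a slab of width $h$, then
\begin{equation}\label{eq:iso}
|E|^\iso\le\tfrac12\Per(E),\qquad |E\cap S|\le h\Per(E).
\end{equation}
If $(P_j)$ is a partition of a bounded set $D$ with $\sum_j\Per(P_j)<\infty$, then by \cite[Theorem 4.17]{AFP}
\begin{equation}\label{eq:part}
\sum\nolimits_j\Per(P_j)=\Per(D)+\sum\nolimits_j\hd(\partial^*P_j\sm\partial^*D).
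\end{equation}
Partitions of $D$ with equibounded total perimeter, ordered by decreasing volume, have a subsequence converging in measure to a partition of $D$. Indeed, \eqref{eq:iso} gives $\sum_{j>N}|P_j|\le CN^{-1/d}$. For $\phi\in SBV(U)$ we use the coarea formula in the form
\begin{equation}\label{eq:coarea}
\int_s^t\hd\big(U\cap\partial^*\{\phi<\tau\}\sm J_\phi\big)\,\mathrm d\tau\le\int_{\{s\le\phi\le t\}}|\nabla\phi|\dx .
\end{equation}

If $a$ is affine, $B$ is a ball or a cube, and $E\subset B$ satisfies $|E|\ge c|B|$, then (see \cite[Lemma 3.6]{CFS})
\begin{equation}\label{eq:aff}
\|a\|_{L^\infty(B)}+\operatorname{diam}(B)\,|\nabla a|\le C(c,d)\fint_E|a|\dx .
\end{equation}
We always write $r\in PR(U)$ with pairwise distinct rigid motions. Since a nonzero skew-symmetric matrix has rank at least two, we then have $J_r=U\cap\bigcup_j\partial^*P_j$. By compactness of partitions and \eqref{eq:aff}, a limit in measure of piecewise rigid functions with equibounded $\hd(J_r)$ is piecewise rigid.

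For $GSBD^p$ we refer to \cite{DM}. If $u\in GSBD^p(U)$ and $|\xi|=1$, then on almost every line parallel to $\xi$ the function $u\cdot\xi$ is of class $SBV$. Its derivative is $e(u)\xi\cdot\xi$, and it jumps only at points of $J_u$, by $\pm[u]\cdot\xi$. If $E$ has finite perimeter, then $u\chi_E\in GSBD^p(U)$ and $J_{u\chi_E}\subset J_u\cup\partial^*E$. Both terms of $\G_1$ are lower semicontinuous along sequences with bounded $\G_1$ that converge in measure \cite{CC2}. The approximate gradient $\nabla u$ exists almost everywhere \cite{CCS}. Concavity gives
\[
\psi(s+t)\le\psi(s)+\psi(t),\qquad\psi(Nt)\le N\psi(t)\quad(N\ge1),\qquad\psi(t)\le\psi(1)(1+t).
\]
In particular, $\G_\psi(u+v,B)\le C(\G_\psi(u,B)+\G_\psi(v,B))$.

We use the following known results, for any exponent $1<p<\infty$.

\begin{theorem}\label{th:known}
Let $U\subset\R^d$ be a bounded open set with Lipschitz boundary.
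\begin{itemize}
\item[(a)] {\rm(\cite{CCS}; see \cite[Theorem 3.3]{CFS})} If $U$ is a ball or a cube and $u\in GSBD^p(U)$, there is $u'\in W^{1,p}(U;\R^d)$ with $|\{u\ne u'\}|^\iso\le C\hd(J_u)$ and $\|e(u')\|_{L^p}\le C\|e(u)\|_{L^p}$, where $C=C(d,p)$.
\item[(b)] {\rm(\cite[Theorem A.1]{CGP})} If $u\in SBD(U)$, $e(u)=0$, and $\hd(J_u)<\infty$, then $u\in PR(U)$.
\item[(c)] {\rm(\cite[Theorem 1.1]{CC1})} If $u\in GSBD^p(U)$, there are bounded $u_k\in SBV^p(U;\R^d)$ with $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p$, and $\hd(J_{u_k}\triangle J_u)\to0$.
\item[(d)] {\rm(\cite[Theorem 2.3]{Fr})} If $w\in SBV^p(U;\R^d)$ and $\eta>0$, there is a function $z$, constant on the sets of a Caccioppoli partition, with $\hd(J_z\sm J_w)\le\eta$ and $\|w-z\|_{L^\infty}\le C(d)\eta^{-1}\|\nabla w\|_{L^1}$.
\item[(e)] {\rm(\cite[Theorems 4.7 and 4.8]{AFP})} If $\|v_k\|_{L^\infty}+\|\nabla v_k\|_{L^p}+\hd(J_{v_k})\le C$ for $v_k\in SBV(U;\R^d)$, then a subsequence converges in $L^1$ to some $v\in SBV^p(U;\R^d)$. Moreover, $\nabla v_k\rightharpoonup\nabla v$ in $L^p$, and $\hd(J_v\cap V)\le\liminf_k\hd(J_{v_k}\cap V)$ for all open $V\subset U$.
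\end{itemize}
\end{theorem}

\subsection{A Poincar\'e inequality and a cut-off construction}
Set
\[
\mathcal N(h,B)=\int_B|e(h)|\dx+\int_{J_h\cap B}\psi(|[h]|)\dH .
\]

\begin{lemma}\label{lem:poinc}
Let $U$ be a ball and let $h\in X_\psi(U)$ satisfy $|\{|h|\le1\}|\ge\frac12|U|$. Then, with $C=C(d,\psi)$,
\[
\int_E\psi(|h|)\dx\le C|E|+C|E|^{1/d}\,\mathcal N(h,U)\qquad\text{for all Borel sets }E\subset U .
\]
\end{lemma}

\begin{proof}
For $x\in U$ and $\xi\in\mathbb S^{d-1}$ let $l=U\cap(x+\R\xi)$ and $N(x,\xi)=\int_l|e(h)|\,\mathrm d\mathcal H^1+\sum_{J_h\cap l}\psi(|[h]|)$. By slicing and subadditivity, for a.e.\ $(x,\xi)$ such that $l$ meets $\{|h|\le1\}$ in a set of positive length we have
\[
\psi(|h(x)\cdot\xi|)\le C+CN(x,\xi).
\]
For fixed $x$, polar coordinates show that these directions $\xi$ have measure at least $c(d)>0$. If $c'=c'(d)$ is small, at least half of them satisfy $|h(x)\cdot\xi|\ge c'|h(x)|$, and hence $c'\psi(|h(x)|)\le\psi(|h(x)\cdot\xi|)$. We integrate over these directions. The radial projection centered at $x$ has tangential Jacobian at most $|x-y|^{1-d}$ at $y\in J_h$, so the area formula gives
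\[
\psi(|h(x)|)\le C+C\int_U|x-y|^{1-d}\,\mathcal N(h,\mathrm dy)\qquad\text{for a.e.\ }x .
\]
It remains to use $\int_E|x-y|^{1-d}\dx\le C|E|^{1/d}$.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $V\subset U$ be bounded open sets, $\varphi\in C_c^\infty(U;[0,1])$, and $w,w'\in X_\psi(U)$. Assume that $w'\in L^p$ and that $\psi(|w-w'|)$ is integrable on $\operatorname{supp}\varphi$. Then there is $t\in(0,1)$ such that
\[
z=\varphi w'+\chi_{\{\varphi>t\}}(w-w')
\]
belongs to $X_\psi(U)$ and, for every Borel set $B\subset V$,
\[
\G_\psi(z,B)\le C\Big(\G_\psi(w,B)+\G_\psi(w',B)+\int_V|\nabla\varphi|^p|w'|^p\dx+\int_{V\cap\{w\ne w'\}}|\nabla\varphi|\,\psi(|w-w'|)\dx\Big).
\]
Moreover, $z=w$ on $\{\varphi=1\}$ and $z=0$ on $\{\varphi=0\}$.
\end{lemma}

\begin{proof}
The term $\varphi w'$ is estimated by $e(\varphi w')=\varphi e(w')+\nabla\varphi\odot w'$ and $|[\varphi w']|\le|[w']|$. Let $h=w-w'$. For a.e.\ $t$ the set $\{\varphi=t\}$ is a smooth compact hypersurface, $h$ is approximately continuous at $\hd$-a.e.\ point of it, and $\int_{\{\varphi=t\}}\psi(|h|)\dH<\infty$. For such $t$ we have $\chi_{\{\varphi>t\}}h\in X_\psi(U)$ and
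\[
\G_\psi(\chi_{\{\varphi>t\}}h,B)\le\G_\psi(h,B)+\int_{V\cap\{\varphi=t\}\cap\{h\ne0\}}\psi(|h|)\dH .
\]
By the coarea formula, the mean of the last integral over $t\in(0,1)$ is the last integral in the statement.
\end{proof}

\section{The piecewise Korn inequality}\label{sec:korn}

\begin{definition}
Let $\Lambda\ge1$. A bounded set $P\subset\R^d$ of finite perimeter and positive volume is \emph{$\Lambda$-regular} if
\begin{itemize}
\item[(R$_1$)] $\Per(P;B_\rho(x))\le\Lambda\rho^{d-1}$ for all $x\in\R^d$ and $\rho>0$;
\item[(R$_2$)] $\min\{|E|,|P\sm E|\}^\iso\le\Lambda\,\hd(\partial^*E\sm\partial^*P)$ for all $E\subset P$ of finite perimeter.
\end{itemize}
\end{definition}

This notion is invariant under translations and dilations. Theorem \ref{th:korn} has two ingredients.

\begin{proposition}[Korn's inequality on regular sets]\label{prop:korn}
Let $P$ be $\Lambda$-regular. Let $u\in SBV^p(\R^d;\R^d)$ be bounded, with $u=0$ outside $P$ and $J_u\subset\partial^*P$. Then there is a skew-symmetric matrix $A$ with
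\[
\|\nabla u-A\|_{L^p(P)}\le C(d,p,\Lambda)\|e(u)\|_{L^p(P)} .
\]
\end{proposition}

\begin{proposition}[Decomposition into regular sets]\label{prop:dec}
For $\eta\in(0,1)$ there is $\Lambda=\Lambda(d,\eta)$ with the following property. For every bounded set $D$ of finite perimeter and every $\delta>0$ there are finitely many disjoint $\Lambda$-regular sets $P_j\subset D$ with
\[
\Big|D\sm\bigcup\nolimits_jP_j\Big|\le\delta,\qquad\sum\nolimits_j\hd(\partial^*P_j\sm\partial^*D)\le\eta\Per(D).
\]
\end{proposition}

We first deduce the theorem, and then prove the two propositions.

\begin{proof}[Proof of Theorem \ref{th:korn}]
Fix $\eta\in(0,1)$ and a compact set $K\subset J_u$ with $\hd(J_u\sm K)<\eta L$. In this proof $C$ depends only on $d$, and $C_\eta$ only on $d,p,\eta$. Let $u_k$ be given by Theorem \ref{th:known}(c). We may assume that $\hd(J_{u_k}\sm K)\le\eta L$.

Cover $K$ by open balls centered in $K$ with total perimeter at most $CL$. Cover $J_{u_k}\sm K$ by countably many open balls with total perimeter at most $C\eta L$. We take all radii smaller than $1/k$. Let $D_k$ be the set $\Omega$ with these balls removed. Then $\Per(D_k)\le CL$, $|\Omega\sm D_k|\to0$, and
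\begin{equation}\label{eq:far}
\Per(D_k;V)\le C\eta L\qquad\text{for every open }V\Subset\Omega\sm K\text{ and all large }k .
\end{equation}
Apply Proposition \ref{prop:dec} to $D_k$ with $\delta=1/k$. We obtain sets $P_j^k$ whose union $H_k$ satisfies $|\Omega\sm H_k|\to0$. No point of $J_{u_k}\cup\partial\Omega$ has density one for $P_j^k$. Hence $u_k\chi_{P^k_j}$, extended by zero, jumps only on $\partial^*P_j^k$. Proposition \ref{prop:korn} gives skew-symmetric matrices $A_j^k$ such that
\[
w_k=\sum\nolimits_j(u_k-A_j^kx)\chi_{P_j^k}\qquad\text{satisfies}\qquad\|\nabla w_k\|_{L^p}\le C_\eta\|e(u_k)\|_{L^p},\quad J_{w_k}\subset\bigcup\nolimits_j\partial^*P_j^k .
\]
By Theorem \ref{th:known}(d) there is a piecewise constant $z_k$ with $\hd(J_{z_k}\sm J_{w_k})\le\eta L$ such that $v_k=w_k-z_k$ satisfies
\[
\|v_k\|_{L^\infty}\le C_\eta|\Omega|^{1-1/p}L^{-1}\|e(u_k)\|_{L^p}.
\]
We have $\hd(J_{v_k})\le CL$. For $V$ as in \eqref{eq:far} and large $k$ we also have $\hd(J_{v_k}\cap V)\le C\eta L$.

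By Theorem \ref{th:known}(e), a subsequence converges in $L^1$ to some $v\in SBV^p(\Omega;\R^d)$. This function satisfies the two norm bounds of the theorem, and $\hd(J_v\sm K)\le C\eta L$. The functions
\[
u_k\chi_{H_k}-v_k=\sum\nolimits_jA_j^kx\,\chi_{P_j^k}+z_k
\]
are piecewise rigid, have equibounded jump sets, and converge in measure to $r=u-v$. Thus $r\in PR(\Omega)$. Since $J_r\sm J_u\subset J_v\sm K$, it suffices to choose $\eta$ with $C\eta\le\theta$.
\end{proof}

\subsection{Korn's inequality on regular sets}
We begin with a rigidity lemma. It says that regions with different limiting rotations are asymptotically separated by the jump set.

\begin{lemma}\label{lem:rigid}
Let $B$ be a ball and $q>1$. Let $u_n\in SBV^q(B;\R^d)$ satisfy $\|\nabla u_n\|_{L^q}+\hd(J_{u_n})\le C$ and $\|e(u_n)\|_{L^q}\to0$. Then, up to a subsequence, $\nabla u_n\to R$ in $L^1(B)$, where $R$ takes countably many values, all skew-symmetric. For each value $A$ there are, along a further subsequence, sets $E_n\subset B$ of finite perimeter with
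\[
|E_n\triangle\{R=A\}|\to0,\qquad\hd(B\cap\partial^*E_n\sm J_{u_n})\to0 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1 (Strong convergence).} Consider the cubes $Q\subset B$ of a grid of side $\rho$. Theorem \ref{th:known}(a) and the classical Korn inequality give matrices $A_Q$ and sets $\omega_Q\subset Q$ with
\[
|\omega_Q|\le\rho\,|\omega_Q|^\iso\le C\rho\,\hd(J_{u_n}\cap Q),\qquad\|\nabla u_n-A_Q\|_{L^q(Q\sm\omega_Q)}\le C\|e(u_n)\|_{L^q(Q)} .
\]
If $|\omega_Q|>\frac12|Q|$, we replace $(\omega_Q,A_Q)$ by $(Q,0)$, which preserves these bounds. In both cases $|Q||A_Q|^q\le C\int_Q|\nabla u_n|^q$. So $A_n^\rho=\sum_QA_Q\chi_Q$ is bounded in $L^q$, uniformly in $n$ and $\rho$. The sets $\omega_Q$ and the uncovered part of $B$ have total volume at most $C\rho$. By H\"older's inequality,
\[
\|\nabla u_n-A_n^\rho\|_{L^1(B)}\le C\rho^{1-1/q}+C\|e(u_n)\|_{L^q(B)} .
\]
For fixed $\rho$ the functions $A^\rho_n$ lie in a bounded subset of a finite-dimensional space. Hence $(\nabla u_n)$ is precompact in $L^1$, and we may assume that $\nabla u_n\to R$.

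\emph{Step 2 (Separation).} Fix $\eta>0$. By Theorem \ref{th:known}(d) there are uniformly bounded functions $v_n$ with $\nabla v_n=\nabla u_n$ and $\hd(J_{v_n}\sm J_{u_n})\le\eta$. By Theorem \ref{th:known}(e),(b), a subsequence converges a.e.\ to a piecewise rigid function $v=\sum_ia_i\chi_{F_i}$ with $\nabla v=R$. This proves the claim on the values of $R$.

Let $\nabla a_j=A$ and $t>0$. By \eqref{eq:coarea} there is $s_n\in(t,2t)$ such that $E_{n,j}=\{|v_n-a_j|<s_n\}$ has finite perimeter and
\[
\hd(B\cap\partial^*E_{n,j}\sm J_{v_n})\le\frac1t\int_{\{|v_n-a_j|\le2t\}}|\nabla v_n-A|\dx .
\]
By Step 1, the upper limit of the right-hand side is at most
\begin{equation}\label{eq:sum}
\sum\nolimits_i\frac{|\nabla a_i-A|}{t}\,\big|F_i\cap\{|a_i-a_j|\le2t\}\big| .
\end{equation}
If $\nabla a_i\ne A$, the matrix $\nabla a_i-A$ has rank at least two, so the $i$-th term is $O(t)$. Moreover, looking at the longest row of this matrix, we see that $\{|a_i-a_j|\le2t\}$ lies in a slab of width $4\sqrt d\,t/|\nabla a_i-A|$. By \eqref{eq:iso} the $i$-th term is therefore at most $4\sqrt d\Per(F_i)$, which is summable. By dominated convergence, \eqref{eq:sum} tends to zero as $t\to0$. Also
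\[
\limsup_n|E_{n,j}\triangle F_j|\le|\{0<|v-a_j|\le2t\}|\to0\qquad\text{as }t\to0 .
\]
Choose finitely many $F_j$ which exhaust $\{R=A\}$ up to volume $\eta$, and let $E_n$ be the union of the corresponding $E_{n,j}$. For small $t$, both quantities in the statement have upper limit at most $2\eta$. Since $R$ does not depend on $\eta$, a diagonal argument concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:korn}]
Subtracting $Ax\,\chi_P$ for a suitable skew-symmetric $A$, we may assume that
\begin{equation}\label{eq:norm}
\int_P\nabla u\dx\quad\text{is symmetric.}
\end{equation}
Set $F=|\nabla u|$, $q=(1+p)/2$, and $C_0=|B_2|(4d\Lambda)^d$.

\emph{Step 1 (An estimate on balls).} We claim that for every $\eps>0$ there is $C_\eps=C_\eps(d,p,\Lambda)$ such that, for all balls $B\subset\R^d$,
\begin{equation}\label{eq:loc}
\fint_B\Big(F-C_0\fint_{2B}F\Big)_+\le\eps\Big(\fint_{2B}F^q\Big)^{1/q}+C_\eps\Big(\fint_{2B}|e(u)|^q\Big)^{1/q}.
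\end{equation}
Otherwise, after rescaling, there are pairs $(P_n,u_n)$ satisfying the hypotheses and \eqref{eq:norm} which violate \eqref{eq:loc} for $B=B_1(0)$ and $C_\eps=n$. Normalize $\fint_{B_2}|\nabla u_n|^q=1$. Then $e(u_n)\to0$ in $L^q(B_2)$, and $\hd(J_{u_n}\cap B_2)$ is bounded by (R$_1$). Let $R$ be given by Lemma \ref{lem:rigid} on $B_2$. In the limit,
\[
\fint_{B_1}\Big(|R|-C_0\fint_{B_2}|R|\Big)_+\ge\eps .
\]
So there is a value $A\ne0$ such that $E=\{R=A\}$ satisfies $|E\cap B_1|>0$ and $|A|>C_0|A||E|/|B_2|$. That is,
\begin{equation}\label{eq:small}
|E|<(4d\Lambda)^{-d}.
\end{equation}
Let $E_n$ be given by the lemma. Since $\nabla u_n=0$ outside $P_n$ and $A\ne0$, we have $|E\sm P_n|\to0$. We may thus replace $E_n$ by $E_n\cap P_n$, and we still have
\[
|E_n\triangle E|\to0,\qquad\hd(B_2\cap\partial^*E_n\sm\partial^*P_n)\to0 .
\]
Let $m_n(s)=|E_n\cap B_s|$ and $m(s)=|E\cap B_s|$, so that $m_n'\to m'$ in $L^1(0,2)$. Along a subsequence, $|P_n|\to V\in[|E|,\infty]$. Applying (R$_2$) to $E_n\cap B_s$ and passing to the limit, we get
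\[
\min\{m(s),V-m(s)\}^\iso\le\Lambda m'(s)\qquad\text{for a.e.\ }s\in(0,2).
\]
Put $m_*=m(3/2)$. If $m_*<V$, we may divide and integrate over $(1,3/2)$, because $m(1)>0$. This gives
\[
\frac1{2\Lambda}\le\int_{m(1)}^{m_*}\frac{\mathrm dt}{\min\{t,V-t\}^\iso}\le\int_0^{m_*}\frac{\mathrm dt}{\min\{t,m_*-t\}^\iso}\le2d\,m_*^{1/d},
\]
against \eqref{eq:small}. Hence $m_*=V$. It follows that $|P_n\triangle E|\to0$, and that $k_n(s)=|P_n\sm B_s|$ satisfies $k_n(3/2)\to0$. For large $n$, (R$_2$) gives $k_n^\iso\le-\Lambda k_n'$ a.e.\ on $(3/2,2)$. If $k_n(2)>0$, integration yields $k_n(3/2)^{1/d}\ge(2d\Lambda)^{-1}$. So $|P_n\sm B_2|=0$ for large $n$, and therefore
\[
\int_{P_n}\nabla u_n\dx\to|E|\,A .
\]
By \eqref{eq:norm} the matrix $A$ is symmetric. It is also skew-symmetric and nonzero, a contradiction. This proves \eqref{eq:loc}.

\emph{Step 2 (Level sets).} Let $M$ be the uncentered maximal operator, and set
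\[
G=\eps\,(MF^q)^{1/q}+C_\eps\,(M|e(u)|^q)^{1/q}.
\]
The right-hand side of \eqref{eq:loc} is at most $\inf_BG$. Fix $\lambda>0$. Since $F\in L^1(\R^d)$, almost every point of $\{F>\lambda\}$ is the center of a largest ball on which $F$ has mean $\lambda$. These balls have bounded radii, and on larger concentric balls the mean is at most $\lambda$. Choose disjoint balls $B^i$ of this family such that the balls $5B^i$ cover almost all of $\{F>\lambda\}$. By \eqref{eq:loc},
\[
\int_{\R^d}(F-C_0\lambda)_+\le\sum_i\int_{5B^i}\Big(F-C_0\fint_{10B^i}F\Big)_+\le5^d\sum_i\int_{B^i}G\le5^d\int_{\{MF\ge\lambda\}}G .
\]
Multiply by $\lambda^{p-2}$ and integrate over $(0,\infty)$. With $C=C(d,p,\Lambda)$ we find
\[
\|F\|_{L^p}^p\le C\int_{\R^d}G\,(MF)^{p-1}\le C\|G\|_{L^p}\|F\|^{p-1}_{L^p}.
\]
As $q<p$, the maximal theorem gives $\|F\|_{L^p}\le C\eps\|F\|_{L^p}+CC_\eps\|e(u)\|_{L^p}$. Since $\|F\|_{L^p}$ is finite, we conclude by choosing $\eps$ small.
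\end{proof}

\subsection{Decomposition into regular sets}

\begin{proof}[Proof of Proposition \ref{prop:dec}]
Let $\kappa=\eta/3$, $M=1+4d/\kappa$, and $\mu=\Per(D;\cdot)$.

\emph{Step 1 (The density bound).} Let $Q_0$ be a half-open cube containing $\overline D$ in its interior. We consider its half-open dyadic subcubes $Q$, with side lengths $l(Q)$. Fix a small dyadic side length $\rho<l(Q_0)$. Let $\mathcal S_0$ consist of the maximal cubes among those with $l(Q)\le\rho$ and $\mu(Q)>Ml(Q)^{d-1}$. Their total volume is at most $\rho\Per(D)$, hence at most $\delta/2$ if $\rho$ is small.

We enlarge $\mathcal S_0$ to a family $\mathcal S$ of selected cubes, treating the side lengths $2\rho,4\rho,\dots$ in this order. For a dyadic cube $R$, let $\ch(R)$ be the family of maximal selected cubes strictly contained in $R$, and put
\[
R^\circ=R\sm\bigcup\nolimits_{Q\in\ch(R)}Q,\qquad w(R)=\mu(R^\circ)+\sum\nolimits_{Q\in\ch(R)}l(Q)^{d-1}.
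\]
A cube $R$ with $l(R)>\rho$ is selected if $w(R)>Ml(R)^{d-1}$. The cube $Q_0$ is selected in any case. We claim that
\begin{equation}\label{eq:w}
w(R)\le2Ml(R)^{d-1}\qquad\text{if $R$ is not contained in a cube of }\mathcal S_0 .
\end{equation}
If $l(R)\le\rho$, then $w(R)\le\mu(R)\le Ml(R)^{d-1}$. Otherwise, each of the $2^d$ subcubes $R'$ of half the side contributes to $w(R)$ either $l(R')^{d-1}$, if it is selected, or $w(R')\le Ml(R')^{d-1}$, if it is not. This proves \eqref{eq:w}.

The sets $Q^\circ$, $Q\in\mathcal S$, form a partition of $Q_0$. The sum $\Sigma=\sum_{Q\in\mathcal S\sm\{Q_0\}}l(Q)^{d-1}$ is finite, and
\[
M\Sigma\le\sum\nolimits_{Q\in\mathcal S}w(Q)=\Per(D)+\Sigma .
\]
The sets $D_Q=D\cap Q^\circ$ satisfy
\begin{equation}\label{eq:DQ}
\partial^*D_Q\subset(\partial^*D\cap Q^\circ)\cup\partial Q\cup\bigcup\nolimits_{Q'\in\ch(Q)}\partial Q',
\end{equation}
where $\partial Q$ can be omitted for $Q=Q_0$. Hence
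\[
\sum\nolimits_{Q\in\mathcal S}\Per(D_Q)\le\Per(D)+4d\Sigma\le(1+\kappa)\Per(D).
\]
Next we show that, for $Q\in\mathcal S\sm\mathcal S_0$,
\begin{equation}\label{eq:upper}
\Per(D_Q;B_s(x))\le C(d)Ms^{d-1}\qquad\text{for all }x\text{ and }s .
\end{equation}
For $s\ge l(Q)/2$ this follows from \eqref{eq:w} and \eqref{eq:DQ}. Otherwise, take a dyadic side length $l\in[s,2s)$. In \eqref{eq:DQ}, the boundaries of cubes of side at least $l$ lie in the grid of side $l$, so they contribute at most $Cs^{d-1}$. What remains in $B_s(x)$ lies in the closures of at most $C$ dyadic cubes $R\subsetneq Q$ of side $l$ which are not contained in a cube of $\ch(Q)$. Each of them contributes at most $2d\,w(R)$, and \eqref{eq:w} applies.

\emph{Step 2 (The isoperimetric inequality).} Let $D'=D_Q$ with $Q\in\mathcal S\sm\mathcal S_0$. Among the countable partitions of $D'$ we minimize
\[
\sum\nolimits_j\big(\Per(P_j)-\kappa|P_j|^\iso\big).
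\]
By \eqref{eq:iso}, each term is at least $(1-\kappa/2)\Per(P_j)\ge0$. Each term is also lower semicontinuous. So a minimizer $(P_j)$ exists, by compactness of partitions and Fatou's lemma. Comparison with the trivial partition gives $\sum_j\Per(P_j)\le(1+\kappa)\Per(D')$.

Let $E\subset P_j$ have finite perimeter, and let $s\le t$ be the volumes of $E$ and $P_j\sm E$ in increasing order. By concavity, $(s+t)^\iso-t^\iso\le(1-1/d)s^\iso$. We compare with the partition in which $P_j$ is split into these two sets. By \eqref{eq:part},
\[
2\,\hd(\partial^*E\sm\partial^*P_j)\ge\kappa\big(s^\iso+t^\iso-(s+t)^\iso\big)\ge\frac\kappa d\,s^\iso .
\]
This is (R$_2$).

Now let $B$ be a ball with $\sum_j\Per(P_j;\partial B)=0$, and let $\pi=\sum_j\Per(P_j;B)$. We compare with the partition formed by $D'\cap B$ and the sets $P_j\sm B$. The total perimeter increases by at most $-\pi+\Per(D';B)+2\hd(\partial B)$. The volume term changes by at most
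\[
\kappa\sum\nolimits_j|P_j\cap B|^\iso\le\tfrac12\big(\pi+\hd(\partial B)\big).
\]
Minimality yields $\pi\le2\Per(D';B)+5\hd(\partial B)$. Together with \eqref{eq:upper}, this gives (R$_1$) for almost all radii, and hence for all radii.

The sets $P_j$ obtained from all $D_Q$ with $Q\notin\mathcal S_0$, together with the sets $D_Q$ with $Q\in\mathcal S_0$, form a partition of $D$. Its total perimeter is at most $(1+\kappa)^2\Per(D)\le(1+\eta)\Per(D)$. We apply \eqref{eq:part}, discard the sets $D_Q$ with $Q\in\mathcal S_0$, and keep sufficiently many of the sets $P_j$.
\end{proof}

\subsection{Truncation and fundamental estimate}
The next lemma is the truncation method that we need.

\begin{lemma}\label{lem:trunc}
Let $U$ be a bounded open set with Lipschitz boundary. Let $w_n\in GSBD^p(U)$ converge to $0$ in measure, with $\sup_n\G_1(w_n,U)<\infty$. Then there are sets $G_n\subset U$ of finite perimeter with
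\[
|w_n|\le1\ \text{ on }G_n,\qquad|U\sm G_n|\to0,\qquad\hd(U\cap\partial^*G_n\sm J_{w_n})\to0 .
\]
\end{lemma}

\begin{proof}
Fix $\theta\in(0,1)$ and write $w_n=v_n+r_n$ as in Theorem \ref{th:korn}, with $r_n=\sum_ja_j^n\chi_{P_j^n}$. Then $\sum_j\Per(P_j^n)\le C$, with $C$ independent of $n$ and $\theta$. Let $H_n$ be the union of the sets $P_j^n$ of volume at least $\theta^d$. By \eqref{eq:iso}, $|U\sm H_n|\le C\theta$.

For large $n$ we have $|a_j^n|\le1+\|v_n\|_{L^\infty}$ on at least half of each of these sets. By \eqref{eq:aff} the corresponding gradients $\nabla a^n_j$ are bounded independently of $n$. So $\tilde w_n=w_n\chi_{H_n}\in SBV^p(U;\R^d)$ has gradients bounded in $L^p$ and tends to $0$ in measure. Hence $\int_{\{|\tilde w_n|\ge1/2\}}|\nabla\tilde w_n|\to0$. By \eqref{eq:coarea} there are $t_n\in(\frac12,1)$ with
\[
\hd\big(U\cap\partial^*\{|\tilde w_n|<t_n\}\sm J_{\tilde w_n}\big)\to0 .
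\]
Put $G_n=H_n\cap\{|\tilde w_n|<t_n\}$. Since $J_{\tilde w_n}\cup(U\cap\partial^*H_n)\subset J_{w_n}\cup J_{r_n}$, the last two quantities in the statement have upper limit at most $C\theta$. A diagonal argument concludes the proof.
\end{proof}

Since $w_n\chi_{G_n}$ is bounded by $1$, we have, for all Borel sets $B\subset U$,
\begin{equation}\label{eq:trunc}
\G_\psi(w_n\chi_{G_n},B)\le\psi(2)\big(\G_1(w_n,B)+\hd(U\cap\partial^*G_n\sm J_{w_n})\big).
\end{equation}

\begin{lemma}[Fundamental estimate]\label{lem:fund}
Let $(\F_n)$ be as in Theorem \ref{th:gamma}. Let $A'\Subset A$ and $B'\subset B$ be open subsets of $\Omega$ with $\overline{B'\cap A}\sm A'\subset B$. Let $u_n,v_n\in X_\psi(\Omega)$ converge to $u$ in measure, and let $\eta>0$. Then there are $y_n\in X_\psi(\Omega)$ converging to $u$ in measure, with $y_n=v_n$ outside $A$ and
\[
\limsup_n\F_n(y_n,A'\cup B')\le\limsup_n\big(\F_n(u_n,A)+\F_n(v_n,B)\big)+\eta .
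\]
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite. By (H$_4^\psi$), the energies $\G_\psi(u_n,A)$ and $\G_\psi(v_n,B)$ are then bounded. Choose open sets $A'\Subset A_0\Subset\dots\Subset A_N\Subset A$ and functions $\varphi_i\in C_c^\infty(A_i;[0,1])$ equal to $1$ near $\overline{A_{i-1}}$. The open sets $T_i=B'\cap(A_i\sm\overline{A_{i-1}})$ are disjoint and lie in $V=B'\cap(A_N\sm\overline{A_0})\Subset A\cap B$.

Apply Lemma \ref{lem:trunc} to $w_n=u_n-v_n$ on a Lipschitz set $U$ with $V\Subset U\Subset A\cap B$, and let $w_n'=w_n\chi_{G_n}$. Then $w_n'\to0$ in $L^p$. Lemma \ref{lem:poinc}, applied on finitely many balls in $A\cap B$ covering $\overline V$, gives $\int_{V\sm G_n}\psi(|w_n|)\to0$. The same lemma, on balls in $\Omega$, shows that $\psi(|w_n|)$ is integrable on $\overline{A_N}$ for large $n$.

Let $z_n^i$ be given by Lemma \ref{lem:cut} for $\varphi_i$, $w_n$, $w_n'$, and put $y_n^i=v_n+z_n^i$. Then $|z_n^i|\le|w_n|$. By (H$_4^\psi$) and \eqref{eq:trunc},
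\[
\sum_{i=1}^N\F_n(y_n^i,T_i)\le C\big(|\Omega|+\G_\psi(u_n,A)+\G_\psi(v_n,B)\big)+o(1),
\]
with $C$ independent of $N$. The set $A'\cup B'$ is covered by $T_i$, the interior of $\{\varphi_i=1\}$, and $B'\sm\operatorname{supp}\varphi_i$. So (H$_1$) and (H$_3$) give
\[
\F_n(y^i_n,A'\cup B')\le\F_n(u_n,A)+\F_n(v_n,B)+\F_n(y_n^i,T_i).
\]
We take $N$ large and choose, for each $n$, the index $i$ that minimizes the last term.
\end{proof}

\section{The global method}\label{sec:global}

We treat Theorems \ref{th:main} and \ref{th:gamma} together. Let $(\F_n)$ satisfy (H$_1$), (H$_3$), and (H$_4$) with the same constants, and set $\m=\limsup_n\m_{\F_n}$. Fix $u\in X_\psi(\Omega)$, and consider the finite measures
\[
\mu(B)=|B|+\hd(J_u\cap B),\qquad\bar\lambda(B)=\beta\big(|B|+\G_\psi(u,B)\big).
\]

\begin{lemma}\label{lem:F=m}
Let $\lambda\le\bar\lambda$ be a Borel measure such that
\begin{itemize}
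\item[(i)] $\m(u,B)\le\lambda(B)$ for all balls $B\Subset\Omega$;
\item[(ii)] $\lambda(\Omega)\le\liminf_k\F_{n_k}(u_k,\Omega)$ whenever $n_k\uparrow\infty$ and $u_k\in X_\psi(\Omega)$ converges to $u$ in measure.
\end{itemize}
Then, for $\mu$-a.e.\ $x_0\in\Omega$,
\[
\frac{\mathrm d\lambda}{\mathrm d\mu}(x_0)=\limsup_{\eps\to0}\frac{\m(u,B_\eps(x_0))}{\mu(B_\eps(x_0))}.
\]
\end{lemma}

The second ingredient connects $u$ to its blow-up across a thin annulus. Given $x_0$ and $\tau\in(0,\frac12)$, we write $B_\eps=B_\eps(x_0)$ and $T_\eps=B_\eps\sm B_{(1-\tau)\eps}$. In the \emph{bulk case} we put $k=d$ and $\bar u=\ell_{x_0,u(x_0),\nabla u(x_0)}$. In the \emph{surface case} we put $k=d-1$ and $\bar u=u_{x_0,u^+(x_0),u^-(x_0),\nu_u(x_0)}$.

\begin{lemma}\label{lem:trans}
For a.e.\ $x_0\in\Omega$ in the bulk case, and for $\hd$-a.e.\ $x_0\in J_u$ in the surface case, there is $C>0$ with the following property. For every $\tau$ and every sequence $\eps\to0$ there are $z_\eps\in X_\psi(B_\eps)$, equal to $u-\bar u$ near $\overline{B_{(1-\tau)\eps}}$ and to $0$ near $\partial B_\eps$, such that
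\[
\limsup_{\eps\to0}\eps^{-k}\big(|T_\eps|+\G_\psi(u,T_\eps)+\G_\psi(\bar u,T_\eps)+\G_\psi(z_\eps,T_\eps)\big)\le C\tau .
\]
\end{lemma}

The last two ingredients restrict the class of competitors, uniformly in the functional. In both statements $x_0\in\Omega$ is arbitrary and $C$ does not depend on $\tau$.

\begin{lemma}\label{lem:sob}
Let $\bar u=\ell_{x_0,u_0,\xi}$. Then
\[
\limsup_{\eps\to0}\ \sup_\F\ \eps^{-d}\big(\m^{1,p}_\F(\bar u,B_\eps)-\m_\F(\bar u,B_{(1-\tau)\eps})\big)\le C\tau,
\]
where $\F$ ranges over the integral functionals satisfying {\rm(H$_4$)}.
\end{lemma}

\begin{lemma}\label{lem:PR}
Let $\bar u=u_{x_0,a,b,\nu}$. Then
\[
\limsup_{\eps\to0}\ \sup_\F\ \eps^{1-d}\big(\m^{PR}_\F(\bar u,B_\eps)-\m_\F(\bar u,B_{(1-\tau)\eps})\big)\le C\tau,
\]
where $\F$ ranges over the functionals satisfying {\rm(H$_1$)} and {\rm(H$_3$)--(H$_5$)} with a given $\sigma$.
\end{lemma}

Lemmas \ref{lem:trans}--\ref{lem:PR} are proved in Sections \ref{sec:bulk} and \ref{sec:surf}. We now deduce the main results.

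\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:gamma}]
\emph{Step 1 (Representation of $\lambda$).} Let $\lambda$ be as in Lemma \ref{lem:F=m}, and let $x_0$ be as in Lemma \ref{lem:trans}. A competitor for $\m_{\F_n}(\bar u,B_{(1-\tau)\eps})$, extended by $u-z_\eps$ to $T_\eps$, is a competitor for $\m_{\F_n}(u,B_\eps)$. A competitor for $\m_{\F_n}(u,B_{(1-\tau)\eps})$, extended by $\bar u+z_\eps$, is a competitor for $\m_{\F_n}(\bar u,B_\eps)$. By (H$_4$), the added energy is at most $(C\tau+o(1))\eps^k$, uniformly in $n$. Letting $n\to\infty$, $\eps\to0$, and $\tau\to0$, we get
\[
\limsup_{\eps\to0}\eps^{-k}\m(u,B_\eps)=\limsup_{\eps\to0}\eps^{-k}\m(\bar u,B_\eps).
\]
Moreover, $\mu(B_\eps)/(\gamma_k\eps^k)\to1$ at almost every point in either case, and $\lambda\ll\mu$. By Lemma \ref{lem:F=m}, $\lambda(B)$ equals the right-hand side of \eqref{eq:rep}, with $f$ and $g$ given by \eqref{eq:fg}.

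For Theorem \ref{th:main} we take $\F_n=\F$ and $\lambda=\F(u,\cdot)$. Then (i) is obvious and (ii) is (H$_2$), so \eqref{eq:rep} follows.

\emph{Step 2 ($\Gamma$-limits).} In the setting of Theorem \ref{th:gamma}, let $\F'$ and $\F''$ be the lower and upper $\Gamma$-limits. They are increasing set functions, and $\F''(u,\cdot)\le\bar\lambda$. Let $U\in\mathcal A(\Omega)$, let $K$ be compact, and let $K\subset A'\Subset A\Subset U$. Apply Lemma \ref{lem:fund} with $B=B'=U\sm K$, with $v_n=u$, and with an optimal sequence $u_n$ for $\F''(u,A)$. The resulting functions equal $u$ outside $A$. Hence
\[
\max\{\F''(u,U),\m(u,U)\}\le\F''(u,A)+\bar\lambda(U\sm K).
\]
As $K$ is arbitrary, $\F''(u,\cdot)$ is inner regular and $\m(u,U)\le\F''(u,U)$. Lemma \ref{lem:fund} with $B'\Subset B$ gives $\F''(u,A'\cup B')\le\F''(u,A)+\F''(u,B)$. By inner regularity, $\F''(u,\cdot)$ is subadditive. All this holds for every subsequence as well.

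Convergence in measure is induced by a separable metric. By \cite[Theorem 8.5]{DMbook} and a diagonal argument, there is a subsequence along which $\F'=\F''$ on all finite unions of rational balls compactly contained in $\Omega$. By inner regularity, $\F'=\F''$ on all of $\mathcal A(\Omega)$.

Along any subsequence with this property, the limit is increasing, inner regular, subadditive, and, being a lower $\Gamma$-limit, superadditive on disjoint open sets. By the De Giorgi--Letta criterion \cite[Theorem 1.53]{AFP}, it is the restriction of a Borel measure $\lambda\le\bar\lambda$. We have just shown (i), and (ii) is the liminf inequality. So Step 1 applies.

\emph{Step 3 (Decoupling).} Clearly $\m_{\F_n}\le\m^{1,p}_{\F_n}$ and $\m_{\F_n}\le\m^{PR}_{\F_n}$ for the respective boundary data. Lemmas \ref{lem:sob} and \ref{lem:PR} give the reverse inequalities for the cell formulas, upon letting $n\to\infty$, $\eps\to0$, and $\tau\to0$. In Theorem \ref{th:main}, Lemma \ref{lem:sob} applies because $\F$ is an integral functional by Step 1.
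\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:F=m}]
The inequality ``$\ge$'' follows from (i) and the Besicovitch derivation theorem. For $t>0$ let $E_t$ be the set of points $x$ such that
\begin{equation}\label{eq:def}
\m(u,B_\eps(x))\le\lambda(B_\eps(x))-t\mu(B_\eps(x))
\end{equation}
for all small $\eps$. It suffices to show that $E_t$ is $\mu$-negligible. Suppose that its outer measure is $2m>0$, and fix $\delta>0$.

We use only balls with radius less than $\delta$, closure in $\Omega$, and $\mu$-null boundary. By the Vitali--Besicovitch covering theorem \cite[Section 1.5.2]{EG}, there are finitely many such balls with disjoint closures which satisfy \eqref{eq:def} and have total $\mu$-measure at least $m$. By the same theorem we can add finitely many balls, keeping the closures disjoint, so that the uncovered set $N\subset\Omega$ satisfies $\bar\lambda(N)\le\delta$. Call all these balls $B^i$. By (i) and \eqref{eq:def},
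\[
\sum\nolimits_i\m(u,B^i)\le\lambda(\Omega)-tm .
\]
For large $n$, let $v$ be an almost minimizer for $\m_{\F_n}(u,B^i)$ in each $B^i$, and let $v=u$ on $N$. Then $v\in X_\psi(\Omega)$ and $v=u$ near $N$. So we can arrange that
\begin{equation}\label{eq:gain}
\F_n(v,\Omega)\le\lambda(\Omega)-tm+2\delta .
\end{equation}
The function $w=v-u$ vanishes near each $\partial B^i$. Slicing in the coordinate directions gives
\[
\int_\Omega\min\{|w|,1\}\dx\le C\delta\sum\nolimits_i\Big(\int_{B^i}|e(w)|\dx+\hd(J_w\cap B^i)\Big)\le C\delta,
\]
where we used \eqref{eq:gain} and the lower bound in (H$_4$). Taking $\delta=1/k$ and suitable $n_k\uparrow\infty$, we obtain functions converging to $u$ in measure for which \eqref{eq:gain} contradicts (ii).
\end{proof}

\section{The bulk density}\label{sec:bulk}

In this section and the next, $\varphi_\eps\in C_c^\infty(B_\eps;[0,1])$ equals $1$ near $\overline{B_{(1-\tau)\eps}}$ and satisfies $|\nabla\varphi_\eps|\le C/(\tau\eps)$.

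\begin{proof}[Proof of Lemma \ref{lem:trans} in the bulk case]
Let $w=u-\bar u$. For a.e.\ $x_0$ we have $\G_\psi(w,B_\eps)=o(\eps^d)$, and $\eps^{-1}w(x_0+\eps\,\cdot)\to0$ in measure on $B_1(0)$. In particular, the first three terms in the statement are at most $(C\tau+o(1))\eps^d$.

Theorem \ref{th:known}(a) gives $w'_\eps\in W^{1,p}(B_\eps;\R^d)$ such that, with $\omega_\eps=\{w\ne w_\eps'\}$,
\[
\int_{B_\eps}|e(w'_\eps)|^p\dx=o(\eps^d),\qquad|\omega_\eps|=o\big(\eps^{d^2/(d-1)}\big)=o(\eps^{d+1}).
\]
The functions $\eps^{-1}w'_\eps(x_0+\eps\,\cdot)$ tend to $0$ in measure, and their strains tend to $0$ in $L^p$. By the Korn--Poincar\'e inequality and \eqref{eq:aff}, they tend to $0$ in $L^p$. Thus $\eps^{-p}\int_{B_\eps}|w_\eps'|^p=o(\eps^d)$.

We also have $\mathcal N(w-w'_\eps,B_\eps)=o(\eps^d)$ by H\"older's inequality. So Lemma \ref{lem:poinc} gives
\[
\eps^{-1}\int_{\omega_\eps}\psi(|w-w'_\eps|)\dx\le C\eps^{-1}|\omega_\eps|+\eps^{-1}|\omega_\eps|^{1/d}\,o(\eps^d)=o(\eps^d).
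\]
Lemma \ref{lem:cut}, applied to $\varphi_\eps$, $w$, $w_\eps'$, now provides $z_\eps$ with $\G_\psi(z_\eps,B_\eps)=o(\eps^d)$.
\end{proof}

The next proof follows the argument of \cite{FPS}.

\begin{proof}[Proof of Lemma \ref{lem:sob}]
It suffices to prove the bound along a subsequence of any given sequence $(\eps_k,\F_k)$ with $\eps_k\to0$. Take almost minimizers $v_k$ for $\m_{\F_k}(\bar u,B_{(1-\tau)\eps_k})$ and extend them by $\bar u$, so that
\[
\F_k(v_k,B_{\eps_k})\le\m_{\F_k}(\bar u,B_{(1-\tau)\eps_k})+C\tau\eps_k^d\le C\eps_k^d .
\]
On $B_1(0)$ let $w_k=\eps_k^{-1}(v_k-\bar u)(x_0+\eps_k\,\cdot)$. Then $\|e(w_k)\|_{L^p}\le C$, $\hd(J_{w_k})\le C\eps_k$, and $w_k=0$ outside $B_{1-\tau}(0)$. Theorem \ref{th:known}(a) gives Sobolev functions $w_k'$ with $|\{w_k'\ne w_k\}|\to0$. They are bounded in $W^{1,p}$ by Korn's inequality and \eqref{eq:aff}.

By the decomposition lemma \cite[Lemma 1.2]{FMP} there are, along a subsequence, $y_k\in W^{1,p}(B_1(0);\R^d)$ such that $|\{y_k\ne w'_k\}|\to0$ and $|\nabla y_k|^p$ is equiintegrable. These functions are bounded in $W^{1,p}$, hence precompact in $L^p$. Take $\varphi\in C_c^\infty(B_1(0))$ equal to $1$ on $B_{1-\tau}(0)$. Then $|\nabla(\varphi y_k)|^p$ is equiintegrable, and $|\{\varphi y_k\ne w_k\}|\to0$ because $\varphi w_k=w_k$.

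The function $\tilde v_k=\bar u+\eps_k(\varphi y_k)((\cdot-x_0)/\eps_k)$ is a Sobolev competitor in $B_{\eps_k}$. Its gradient equals $\nabla v_k$ a.e.\ on $\{\tilde v_k=v_k\}$. Since $\F_k$ is an integral functional,
\[
\F_k(\tilde v_k,B_{\eps_k})\le\F_k(v_k,B_{\eps_k})+\beta\int_{\{\tilde v_k\ne v_k\}}\big(1+|e(\tilde v_k)|^p\big)\dx=\F_k(v_k,B_{\eps_k})+o(\eps_k^d).\qedhere
\]
\end{proof}

\section{The surface density}\label{sec:surf}

\begin{proof}[Proof of Lemma \ref{lem:trans} in the surface case]
Let $w=u-\bar u$. For $\hd$-a.e.\ $x_0\in J_u$ we have
\[
\eps^{1-d}\int_{B_\eps}|e(u)|^p\dx\to0,\qquad\eps^{1-d}\G_\psi(u,B_\eps)\to\gamma_{d-1}\psi(|[u](x_0)|).
\]
Hence the first three terms in the statement, and also $\G_\psi(w,T_\eps)$, are at most $(C\tau+o(1))\eps^{d-1}$.

We use the blow-up result \cite[Lemma 6.1(i),(ii)]{CFS}. For each $\theta\in(0,1)$ and $\hd$-a.e.\ $x_0\in J_u$, it gives functions $u_\eps$ with $|\{u_\eps\ne u\}|=o(\eps^d)$ and $\int_{B_{(1-\theta)\eps}}|u_\eps-\bar u|^p=o(\eps^{d-1+p})$. Taking $\theta=1/j$, we may thus assume that
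\[
\hat w_\eps=\eps^{1/p-1}\,w(x_0+\eps\,\cdot)\to0\qquad\text{in measure on }B_1(0).
\]
The energies $\G_1(\hat w_\eps,B_1(0))$ are bounded, since $\int_{B_1(0)}|e(\hat w_\eps)|^p=\eps^{1-d}\int_{B_\eps}|e(u)|^p$. We apply Lemma \ref{lem:trunc} and scale back. This gives sets $G_\eps\subset B_\eps$ such that $w'_\eps=w\chi_{G_\eps}$ satisfies $|w'_\eps|\le\eps^{1-1/p}\le1$ and
\[
|B_\eps\sm G_\eps|=o(\eps^d),\qquad\hd(B_\eps\cap\partial^*G_\eps\sm J_w)=o(\eps^{d-1}).
\]
By dominated convergence in the rescaled variables, $\eps^{-p}\int_{B_\eps}|w'_\eps|^p=o(\eps^{d-1})$. As in \eqref{eq:trunc},
\[
\G_\psi(w'_\eps,T_\eps)\le C\G_\psi(w,T_\eps)+o(\eps^{d-1}).
\]
Since $\mathcal N(w,B_\eps)=O(\eps^{d-1})$, Lemma \ref{lem:poinc} gives $\eps^{-1}\int_{B_\eps\sm G_\eps}\psi(|w|)=o(\eps^{d-1})$. Lemma \ref{lem:cut}, applied to $\varphi_\eps$, $w$, $w'_\eps$, provides $z_\eps$ with $\G_\psi(z_\eps,T_\eps)\le(C\tau+o(1))\eps^{d-1}$.
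\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:PR}]
If $a=b$, then $\m_\F^{PR}(\bar u,B_\eps)\le\beta|B_\eps|$ and there is nothing to prove. Let $a\ne b$. No constant below depends on $\F$ or $\eps$. Take an almost minimizer $v$ for $\m_\F(\bar u,B_{(1-\tau)\eps})$ and extend it by $\bar u$ to $\Omega$, so that
\begin{equation}\label{eq:v}
\F(v,B_\eps)\le\m_\F(\bar u,B_{(1-\tau)\eps})+C\tau\eps^{d-1}\le C\eps^{d-1}.
\end{equation}
Then $\G_1(v,B_\eps)\le C\eps^{d-1}$. For $\theta\in(0,1)$, Theorem \ref{th:korn} on $B_\eps$ gives $r=\sum_ja_j\chi_{P_j}\in PR(B_\eps)$ with
\[
\hd(J_r\sm J_v)\le C\theta\eps^{d-1},\qquad\|v-r\|_{L^\infty(B_\eps)}\le C_\theta\,\eps^{1-1/p}.
\]

We now restore the boundary values. Let $T^\pm$ be the two open halves of $T_\eps$ on which $v=a$ and $v=b$, respectively. They are connected Lipschitz sets which do not meet $J_v$. By the relative isoperimetric inequality,
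\[
\sum\nolimits_j\min\{|P_j\cap T^\pm|,|T^\pm\sm P_j|\}\le C_\tau\eps\,\hd(J_r\cap T^\pm)\le C_\tau\theta\eps^d .
\]
If $\theta$ is small in terms of $\tau$, there are therefore sets $P^\pm$ of the partition with $|T^\pm\sm P^\pm|\le C_\tau\theta\eps^d\le\frac12|T^\pm|$. By \eqref{eq:aff}, the rigid motions on $P^+$ and $P^-$ differ from $a$ and $b$, respectively, by at most $C_{\theta,\tau}\eps^{1-1/p}$ on all of $B_\eps$. In particular, $P^+\ne P^-$ for small $\eps$.

Let $r'$ equal $a$ on $P^+$, $b$ on $P^-$, and $r$ elsewhere. Then $J_{r'}\subset J_r$ and $|T_\eps\cap\{r'\ne\bar u\}|\le C_\tau\theta\eps^d$. Choose $s\in((1-\tau)\eps,\eps)$ such that $r'$ is approximately continuous $\hd$-a.e.\ on $\partial B_s$ and
\[
\hd(\partial B_s\cap\{r'\ne\bar u\})\le C_\tau\theta\eps^{d-1}.
\]
Let $\tilde r=r'$ in $B_s$ and $\tilde r=\bar u$ in $\Omega\sm B_s$. Then $\tilde r\in PR(\Omega)$ and
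\[
\|\tilde r-v\|_{L^\infty(\Omega)}\le t_\eps:=C_{\theta,\tau}\eps^{1-1/p},\qquad\hd(J_{\tilde r}\sm J_v)\le C_\tau\theta\eps^{d-1}.
\]
So $\tilde r\in X_\psi(\Omega)$, and $|[\tilde r]|\le2t_\eps$ on $J_{\tilde r}\sm J_v$. We use (H$_5$) on $B_\eps\cap J_{\tilde r}\cap J_v$ and (H$_4$) on the rest of $B_\eps$. For small $\eps$ this gives
\[
\m_\F^{PR}(\bar u,B_\eps)\le\F(\tilde r,B_\eps)\le(1+\sigma(t_\eps))\,\F(v,B_\eps)+\beta|B_\eps|+C_\tau\theta\eps^{d-1}.
\]
We conclude by \eqref{eq:v}, letting first $\eps\to0$ and then $\theta\to0$.
\end{proof}

\section{Two counterexamples}\label{sec:ex}

\begin{proof}[Proof of Proposition \ref{prop:ex}{\rm(a)}]
Let $\Omega=B_1(0)$, $\Pi=\{x_d=0\}$, and $u_0=\exp(x_1)\,e_1\chi_{\{x_d>0\}}$. Define
\[
\F(u,B)=\int_B|e(u)|^p\dx+2\hd(J_u\cap B)+\hd(J_{u-u_0}\cap B)-\hd(\Pi\cap B).
\]
The surface part is concentrated on $J_u$. Its density is $1$ at the points of $\Pi$ where $[u]=[u_0]$, it is $2$ at the other points of $J_u\cap\Pi$, and it is $3$ outside $\Pi$. So (H$_1$), (H$_3$), and (H$_4$) hold with $\psi\equiv1$. Condition (H$_2$) holds because each term is lower semicontinuous along sequences of bounded energy.

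The first component of a rigid motion does not depend on $x_1$. Hence, for $r\in PR(\Omega)$, we have $[r]\ne[u_0]$ $\hd$-a.e.\ on $\Pi\cap\Omega$, and so $\F(r,B)\ge2\hd(J_r\cap B)$. Suppose that $r=u_{x_0,a,b,e_d}$ near $\partial B_\eps(x_0)$, with $a\ne b$. Slicing in directions $\xi\to e_d$ with $(a-b)\cdot\xi\ne0$ gives $\hd(J_r\cap B_\eps(x_0))\ge\gamma_{d-1}\eps^{d-1}$. Thus the cell formula with $\m^{PR}_\F$ is at least $2$, whereas $\F(u_0,\cdot)$ has density $1$ on $\Pi$.
\end{proof}

The second example is an infinite chain of levers, each of which multiplies the displacement by $-7$. The joints are thin enough to turn at a finite total cost, but too thick to be broken at a bounded cost.

\begin{proof}[Proof of Proposition \ref{prop:ex}{\rm(b)}]
Put $y_k=2^{-k}$ for $k\ge0$. For $k\ge1$ let
\[
P_k=(y_k,y_{k-1})\times(0,y_k),\qquad z_k=\tfrac18y_k+\tfrac78y_{k-1},\qquad h_k=\tfrac18\,4^{-k},
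\]
and let $P_0=(0,1)\times(-1,0)$. The joints are the segments
\[
I_k=(z_k-h_k,z_k+h_k)\times\{0\}\subset\partial P_k\cap\partial P_0,\qquad I_k'=\{y_k\}\times(0,h_k)\subset\partial P_k\cap\partial P_{k+1}.
\]
Let $c_n=1/n$ on $\bigcup_{k\ge1}\partial P_k\sm\bigcup_{k\ge1}(I_k\cup I_k')$, and $c_n=1$ elsewhere. Define
\[
u(x)=-\tfrac87(-14)^k\,(-x_2,\,x_1-z_k)\quad\text{on }P_k,\ k\ge1,\qquad u=0\quad\text{elsewhere}.
\]
Then $u\in PR(\Omega)\subset GSBD^p(\Omega)$. The rigid motion on $P_k$ takes the values $(-7)^ke_2$, $0$, and $(-7)^{k-1}e_2$ at $(y_k,0)$, $(z_k,0)$, and $(y_{k-1},0)$, respectively. Hence $|[u]|\le C14^kh_k$ on $I_k\cup I_k'$, and
\[
\sum\nolimits_k\int_{I_k\cup I_k'}|[u]|\,\mathrm d\mathcal H^1\le C\sum\nolimits_k(14/16)^k<\infty .
\]
Since $u$ is bounded away from the origin, the constant sequence gives the bound on the upper $\Gamma$-limit.

Suppose now that $v_n\to u$ in measure and that $\F_n(v_n,\Omega)\le C$ along a subsequence. Below, $C$ is independent of $n$ and $k$. Since $c_n\ge1/n$, we have $v_n\in SBD(\Omega)\subset L^1(\Omega;\R^2)$ by \cite[Proposition 3.2]{CFS}. Since $c_n=1$ in the open squares, $|Ev_n|(P_k)\le C$. The Korn--Poincar\'e and trace inequalities in $BD$ \cite{Tem} give rigid motions $a_k=a_k^n$, $k\ge0$, with
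\begin{equation}\label{eq:BD}
2^k\|v_n-a_k\|_{L^1(P_k)}+\|v_n-a_k\|_{L^1(\partial P_k)}\le C,
\end{equation}
where the second norm is that of the inner trace. Since $c_n=1$ on the joints, it follows that
\[
\int_{I_k}|a_k-a_0|\,\mathrm d\mathcal H^1+\int_{I_k'}|a_k-a_{k+1}|\,\mathrm d\mathcal H^1\le C .
\]
The function $b_k=(a_k-a_0)\cdot e_2$ is affine and depends only on $x_1$. Therefore
\[
|b_k(z_k)|+|b_k(y_k)-b_{k+1}(y_k)|\le C4^k,\qquad 8b_k(z_k)=b_k(y_k)+7b_k(y_{k-1}).
\]
So $s_k=b_k(y_k)$ satisfies $|s_{k+1}+7s_k|\le C4^k$, that is,
\[
\big|(-7)^{-k-1}s_{k+1}-(-7)^{-k}s_k\big|\le C(4/7)^k .
\]
For fixed $n$, the integrability of $v_n$, \eqref{eq:BD}, and \eqref{eq:aff} give $s_k=O(4^k)$. In particular, $7^{-k}s_k\to0$ as $k\to\infty$. Summing the last estimate from $k$ to infinity, we obtain $|s_k|\le C4^k$, now uniformly in $n$.

On the other hand, fix $k$ and let $n$ be large. By convergence in measure and \eqref{eq:BD}, we have $|u-a_k|\le C2^k$ on half of $P_k$ and $|a_0|\le C$ on half of $P_0$. Since $u$ is affine on $P_k$, \eqref{eq:aff} gives $|s_k-(-7)^k|\le C2^k$. Hence $7^k\le C4^k$ for every $k$, which is absurd. So the lower $\Gamma$-limit on $\Omega$ is infinite.

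Finally, by monotone convergence, a functional of the form \eqref{eq:rep} satisfies $\F(u,\Omega)=\sup_{\rho>0}\F(u,\Omega\sm\overline{B_\rho(0)})$. It therefore cannot be the $\Gamma$-limit of a subsequence.
\end{proof}

\end{document}
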